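\documentclass[12pt]{amsart}
\usepackage{times}
\usepackage{amsfonts,amsthm,amsmath}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{resultA}{Theorem A}
\newtheorem*{resultB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\title[Renormalized free entropy]{All generating sets of a diffuse von Neumann algebra\\ have the same renormalized free entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any finite tuple of selfadjoint generators of a diffuse tracial von Neumann algebra $N$, and let $S$ be a semicircular family free from $N$. We show that, after an explicit Fuglede--Kadison determinant is subtracted, Voiculescu's free entropy $\chi(X+\epsilon S:S)$ converges as $\epsilon\to0$, and that the limit is exactly the $1$-bounded entropy $h(N)$. This renormalized free entropy is therefore independent of the generators, although the free entropy dimension is not. For one generator the result is Voiculescu's logarithmic energy formula. For Kazhdan generators of a property T factor, the same expansion holds for $\chi(X+\epsilon S)$ itself. This determines up to $o(1)$ a quantity that Jung and Shlyakhtenko found up to $o(|\log\epsilon|)$, and Hayes, Jekel and Kunnawalkam Elayavalli up to $O(1)$.
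\end{abstract}

\maketitle

\section*{Introduction}

Voiculescu \cite{V2,V3} measures the size of a selfadjoint $p$-tuple $X$ by adding a small free semicircular family and taking the free entropy of the result. The leading term as $\epsilon\to0$ gives the free entropy dimension
\[
\delta_0(X)=p+\limsup_{\epsilon\to0}\frac{\chi(X+\epsilon S:S)}{|\log\epsilon|}.
\]
A basic problem of the subject has been to decide what part of these asymptotics depends only on the algebra $N=W^*(X)$.

For many algebras the leading term does. Suppose that $N$ is diffuse and embeds into $R^\omega$. Then $\delta_0(X)=1$ if $N$ is hyperfinite, has property $\Gamma$ or a Cartan subalgebra, or is not prime \cite{V3,Ge,Jhyp}. Jung \cite{J} explained these results through the notion of strong $1$-boundedness. Hayes \cite{H} extracted from it an invariant $h(N)$, the $1$-bounded entropy, which counts microstates up to unitary conjugation and is $<\infty$ exactly when $N$ is strongly $1$-bounded.

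Jung and Shlyakhtenko \cite{JS} added the property T algebras to this list, by showing that their microstates gather near well separated unitary orbits. Hayes, Jekel and Kunnawalkam Elayavalli \cite{HJK} then proved that $h(N)<\infty$ for property T factors.

In general the leading term is not an invariant, since OpenAI \cite{O} has shown that $L(\mathbb F_2)\cong L(\mathbb F_3)$. What is known to survive is the dichotomy between $h(N)<\infty$ and $h(N)=\infty$; see \cite{S2} for its meaning for groups. The known comparisons of $h$ with free entropy \cite{J,H} lose a bounded amount that depends on the generators. They also need an extra hypothesis, such as a generator of finite free entropy. So they do not identify the constant term of $\chi(X+\epsilon S:S)$, even for the canonical generators of $L(\mathbb Z^2)$.

We show that the constant term is where the invariance lies. Let $\mu$ be the distribution, with respect to $\tau\otimes\tau$, of
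\[
\Delta_X=\sum_{j=1}^p(X_j\otimes1-1\otimes X_j^{op})^2\in N\bar\otimes N^{op},
\]
and put
\[
\Phi_X(\epsilon)=(p-1)\log\epsilon+\frac12\int\log(\lambda+\epsilon^2)\,d\mu(\lambda)+\frac p2\log(2\pi e)+\frac14 .
\]

\begin{resultA}
Let $X$ be any finite tuple of selfadjoint generators of a diffuse tracial von Neumann algebra $N$. Then
\[
\lim_{\epsilon\to0}\big[\chi(X+\epsilon S:S)-\Phi_X(\epsilon)\big]=h(N)
\]
in $[-\infty,\infty]$. In particular, this limit exists and is the same for all generating tuples of $N$.
\end{resultA}

Nothing is assumed about the spectrum of $\Delta_X$ or about relations among the generators. If $p=1$, then $h(N)=0$ and $\Phi_X(\epsilon)$ tends to
\[
\iint\log|s-t|\,d\nu(s)\,d\nu(t)+\tfrac34+\tfrac12\log2\pi,
\]
where $\nu$ is the law of $X$. This is Voiculescu's one variable formula \cite{V2}. Theorem A says that the formula persists in several variables, and that the only correction is a von Neumann algebra invariant. When $h(N)$ is finite, it also gives a change of variables formula between arbitrary generating tuples $X$ and $X'$, with no smoothness assumption:
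\[
\chi(X+\epsilon S:S)-\chi(X'+\epsilon S':S')=\Phi_X(\epsilon)-\Phi_{X'}(\epsilon)+o(1).
\]

For property T factors the presence of $S$ can be removed. Call a generating tuple $X$ of a $\mathrm{II}_1$ factor $N$ a \emph{Kazhdan tuple} if there is $\kappa>0$ such that
\begin{equation}\label{kazhdan}
\sum_j\|X_j\xi-\xi X_j\|^2\geq\kappa\|\xi-P\xi\|^2
\end{equation}
for every vector $\xi$ in every normal Hilbert $N$-$N$ bimodule, where $P$ is the projection onto the central vectors. Every property T factor has such a tuple \cite{CJ,HJK}.

\begin{resultB}
If $X$ is a Kazhdan tuple generating a $\mathrm{II}_1$ factor $N$, then, as $\epsilon\to0$,
\[
\chi(X+\epsilon S)=(p-1)\log\epsilon+\frac12\int\log\lambda\,d\mu(\lambda)+\frac p2\log(2\pi e)+\frac14+h(N)+o(1).
\]
Both sides are finite if $N$ embeds into $R^\omega$, and both are $-\infty$ otherwise.
\end{resultB}

The tuples $X+\epsilon S$ are those studied by Brown \cite{B}. For $L(SL_3(\mathbb Z))$ every term in Theorem B is explicit (Remark \ref{groups}). We do not settle whether $h(N)\le0$ for every property T factor, which is the question left open in \cite{HJK}. Theorem B identifies $h(N)$ as the only unknown term in the expansion.

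The proof makes the picture of \cite{JS} exact: $h(N)$ counts the orbits, and a neighborhood of each orbit contributes $\Phi_X(\epsilon)$. The difficulty is that $\Delta_X$ may have any amount of spectrum near $0$. An orbit can then come close to itself, and a tubular neighborhood formula is not available. For the upper bound we use the Cayley transform. For the lower bound we thicken the unitary group inside $M_k(\mathbb C)$, where the relevant integral is exactly Gaussian. This gives a version of Shannon's rate--distortion bound \cite{Sh}, and the identity of Guo, Shamai and Verd\'u \cite{GSV} turns it into a differential inequality with the sharp constant. Volume estimates for orbits were used by Jung in \cite{Jhyp}, and Fuglede--Kadison determinants appear as bounded error terms in \cite{S1}. Theorem B also uses Popa's method of finding central vectors in a basic construction \cite{P}.

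\section{Unitary Orbits and Gaussian Integrals}

We fix a diffuse tracial von Neumann algebra $(N,\tau)$, a generating $p$-tuple $X$ of selfadjoint elements, and $R>\max_j\|X_j\|$. The standard semicircular $p$-tuple $S$ is free from $N$, and $M=N*W^*(S)$. Operations on tuples are entrywise, and $\|A\|_2^2=\sum_j\|A_j\|_2^2$. On $M_k(\mathbb C)$ the norm $\|\cdot\|_2$ comes from the normalized trace $\tr_k$.

\begin{notation}
(a) Spaces of $k\times k$ matrices and of tuples of them carry the Euclidean norm $k\|\cdot\|_2$, and $\vol$ is the associated Lebesgue measure. A standard Gaussian vector in $M_k^{sa}(\mathbb C)$ is then a GUE matrix.

(b) $dU$ is the Haar probability measure on $U_k$, and $(2\pi)^{k^2/2}\omega_k$ is the Riemannian volume of $U_k$ in this metric.

(c) For a selfadjoint tuple $A$ put
\[
\partial_AH=(i[H,A_j])_j,\qquad \partial_A^*T=\sum_ji[A_j,T_j],\qquad \Delta_A=\partial_A^*\partial_A .
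\]
If $A$ consists of matrices, $\mu_A$ is the normalized eigenvalue distribution of $\Delta_A$ on $M_k^{sa}(\mathbb C)$, or equivalently on $M_k(\mathbb C)$.
\end{notation}

The volume of $U_k$ is $k^{k^2/2}(2\pi)^{k(k+1)/2}/\prod_{j<k}j!$ (see \cite{Mac}). Stirling's formula gives
\begin{equation}\label{omega}
\lim_{k\to\infty}k^{-2}\log\omega_k=\tfrac34 .
\end{equation}

The two lemmas of this section concern arbitrary matrices. The first bounds an orbital integral from below.

\begin{lemma}\label{cayley}
Let $A,T\in(M_k^{sa}(\mathbb C))^p$ with $\|T_j\|\le\rho$ for all $j$. Let $\epsilon,\eta>0$ and $c=p\rho^2/\eta+1/2$. Then
\[
\int\exp\Big(-\frac{k^2}{2\epsilon^2}\|A+\epsilon T-UAU^*\|_2^2\Big)dU
\geq\frac{e^{-k^2\|T\|_2^2/2}}{\omega_k\det\big((1+\eta)\epsilon^{-2}\Delta_A+c\big)^{1/2}} .
\]
\end{lemma}

\begin{proof}
For selfadjoint $H$ put $b=(1-iH/2)^{-1}$ and $U=2b-1$. The map $H\mapsto U$ is injective. Its derivative in the direction $H'$ is $ibH'b^*U$, so its Jacobian is
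\[
\det(1+H^2/4)^{-k}\geq e^{-k^2\|H\|_2^2/4}.
\]
A direct computation gives $UAU^*-A=b(\partial_AH)b^*$.

Since $\|b\|\le1$ and $\|b-1\|_2\le\|H\|_2/2$, we have $\|b^*Tb-T\|_2\le\sqrt p\,\rho\|H\|_2$. Hence
\begin{align*}
\|\epsilon T-b(\partial_AH)b^*\|_2^2
&\le\epsilon^2\|T\|_2^2-2\epsilon\langle b^*Tb,\partial_AH\rangle+\|\partial_AH\|_2^2\\
&\le\epsilon^2\|T\|_2^2-2\epsilon\langle T,\partial_AH\rangle+(1+\eta)\|\partial_AH\|_2^2+\frac{p\rho^2\epsilon^2}{\eta}\|H\|_2^2 .
\end{align*}
The integral is therefore at least $(2\pi)^{-k^2/2}\omega_k^{-1}e^{-k^2\|T\|_2^2/2}$ times
\[
\int\exp\Big(\frac{k^2}{\epsilon}\langle T,\partial_AH\rangle-\frac{k^2}2\big\langle((1+\eta)\epsilon^{-2}\Delta_A+c)H,H\big\rangle\Big)\,d\vol(H).
\]
Deleting the linear term can only decrease this Gaussian integral, and the lemma follows.
\end{proof}

The second lemma goes in the opposite direction. For a probability measure $\nu$ on $U_k$, let $D(\nu)$ be its relative entropy with respect to Haar measure.

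\begin{lemma}\label{rate}
Let $0<\eta\le1/2$. There is a bounded continuous function $\varphi$ on $[0,\infty)$, with limit $-\frac12\log(1+\eta)$ at infinity, such that the following holds for all large $k$. For all $A,B\in(M_k^{sa}(\mathbb C))^p$, all $t>0$ and all probability measures $\nu$ on $U_k$,
\begin{multline*}
k^{-2}D(\nu)\geq k^{-2}\log\frac{\omega_k}2-4\eta+\int\Big[\frac12\log\Big(1+\frac\lambda t\Big)+\varphi\Big(\frac\lambda t\Big)\Big]d\mu_A(\lambda)\\
-\frac{1+4\eta}{2t}\int\|UAU^*-B\|_2^2\,d\nu(U).
\end{multline*}
\end{lemma}

\begin{proof}
Define $L:M_k(\mathbb C)\to M_k(\mathbb C)^p$ by $LZ=ZA-BZ$. Then
\begin{equation}\label{ambient}
\int_{M_k(\mathbb C)}\exp\Big(-\frac{k^2}2\Big(\frac{\|LZ\|_2^2}t+\eta\|Z\|_2^2\Big)\Big)d\vol(Z)=\frac{(2\pi)^{k^2}}{\det(t^{-1}L^*L+\eta)},
\end{equation}
where the determinant is taken over $\mathbb C$.

Restrict this integral to the matrices $Z=(1+K)U$ with $U\in U_k$, $K=K^*$ and $\|K\|\le\eta$. These polar coordinates are injective. Their Jacobian is the determinant of $H\mapsto H+(KH+HK)/2$ on $M_k^{sa}(\mathbb C)$, which is at least $(1-\eta)^{k^2}\ge e^{-2\eta k^2}$. Also $\eta\|Z\|_2^2/2\le2\eta$.

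Fix $U$, and write $A'=UAU^*$ and $E=A'-B$. Then $\|LZ\|_2=\|E+[K,A']+EK\|_2$. The mean of its square over the two values $\pm K$ is
\[
\|E\|_2^2+\|[K,A']+EK\|_2^2\le(1+2\eta)\|E\|_2^2+(1+\eta)\|\partial_{A'}K\|_2^2 .
\]
By convexity of the exponential, we may use this bound when integrating over the symmetric set $\{\|K\|\le\eta\}$.

Consider the centered Gaussian measure on $M_k^{sa}(\mathbb C)$ with inverse covariance $(1+\eta)t^{-1}\Delta_{A'}+9\eta^{-2}$. Its covariance is at most that of $(\eta/3)G$, where $G$ is a GUE matrix. By Anderson's inequality \cite{A}, it gives the symmetric convex set $\{\|K\|\le\eta\}$ mass at least $\mathbb P(\|G\|\le3)$, and this is at least $1/2$ for large $k$. As $\Delta_{A'}$ and $\Delta_A$ have the same eigenvalues,
\[
\int_{\|K\|\le\eta}e^{-k^2(1+\eta)\|\partial_{A'}K\|_2^2/2t}\,d\vol(K)\geq\frac{(2\pi)^{k^2/2}}{2\det\big((1+\eta)t^{-1}\Delta_A+9\eta^{-2}\big)^{1/2}} .
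\]
Integrating over $U$ and comparing with \eqref{ambient}, we obtain
\begin{equation}\label{orbital}
\int e^{-k^2(1+2\eta)\|UAU^*-B\|_2^2/2t}\,dU\le\frac{2e^{4\eta k^2}}{\omega_k}\cdot\frac{\det\big((1+\eta)t^{-1}\Delta_A+9\eta^{-2}\big)^{1/2}}{\det(t^{-1}L^*L+\eta)} .
\end{equation}

It remains to compare $L^*L$ with $\Delta_A$. Let $r=\min_U\|UAU^*-B\|_2$. Conjugating $B$ does not change the singular values of $L$, so for this comparison we may assume $\|A-B\|_2=r$. Then $L$ differs from $Z\mapsto ZA-AZ$ by an operator of Hilbert--Schmidt norm $kr$. Let $s_i'$ and $s_i$ be the ordered singular values of these two maps. The $s_i^2$ are the eigenvalues of $\Delta_A$, and Mirsky's inequality \cite{Mi} gives $\sum_i(s_i-s_i')^2\le k^2r^2$.

There is a bounded continuous function $\psi$, vanishing at infinity, such that
\[
\log(s'^2+\eta)\geq\log(1+s^2)-\eta(s-s')^2-\psi(s)\qquad(s,s'\geq0).
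\]
Indeed, the required correction is bounded for bounded $s$. As $s\to\infty$, the two logarithms differ by $o(1)$ when $|s-s'|\le\sqrt s$, and the quadratic term dominates when $|s-s'|>\sqrt s$. Applying this inequality to $s_i/\sqrt t$ and $s_i'/\sqrt t$ gives
\begin{equation}\label{detL}
k^{-2}\log\det(t^{-1}L^*L+\eta)\geq\int\Big[\log\Big(1+\frac\lambda t\Big)-\psi\big(\sqrt{\lambda/t}\big)\Big]d\mu_A-\frac{\eta r^2}t .
\end{equation}

Finally, $D(\nu)\geq\int F\,d\nu-\log\int e^F\,dU$ for every bounded measurable $F$. Take for $F$ the exponent in \eqref{orbital}, and use \eqref{detL} together with $r^2\le\int\|UAU^*-B\|_2^2\,d\nu$. This proves the lemma with
\[
\varphi(x)=\tfrac12\log(1+x)-\tfrac12\log\big((1+\eta)x+9\eta^{-2}\big)-\psi(\sqrt x).\qedhere
\]
\end{proof}

\section{The Main Estimate}

We use the microstate spaces $\Gamma_R(X;m,k,\gamma)$ of \cite{V2}. Their elements are selfadjoint matrix tuples of norm at most $R$ whose moments of degree at most $m$ are within $\gamma$ of those of $X$. The space $\Gamma_{R'}(Y:S;m,k,\gamma)$ is the projection of $\Gamma_{R'}(Y,S;m,k,\gamma)$ to the $Y$ coordinates. Our normalization of $\vol$ absorbs the usual term $\frac p2\log k$, so
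\[
\chi(Y:S)=\sup_{R'}\inf_{m,\gamma}\limsup_{k\to\infty}k^{-2}\log\vol\Gamma_{R'}(Y:S;m,k,\gamma).
\]

Let $P_\delta(\Gamma)$ be the largest number of points of $\Gamma$ whose unitary orbits are pairwise more than $\delta$ apart in $\|\cdot\|_2$. Set
\[
h_\delta=\inf_{m,\gamma}\limsup_{k\to\infty}k^{-2}\log P_\delta\big(\Gamma_R(X;m,k,\gamma)\big),\qquad h(N)=\sup_{\delta>0}h_\delta .
\]
This is Hayes' $1$-bounded entropy, and it does not depend on $X$ or $R$ (\cite[Appendix A]{H}; see also \cite{HJK}). It is nonnegative if $N$ embeds into $R^\omega$, and is $-\infty$ otherwise.

A statement holds for \emph{good microstates} if, for some $m$ and $\gamma$, it holds for all microstates with these parameters in all large dimensions. We need three elementary facts.

First, the moments of $\mu_A$ are polynomials in the moments of $A$. So for good microstates $A$ of $X$, the integral $\int f\,d\mu_A$ is as close as we wish to $\int f\,d\mu$. This is uniform for $f$ in a compact subset of $C[0,4pR^2]$.

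Second, $\mu(\{0\})=0$, because no nonzero Hilbert--Schmidt operator commutes with a diffuse algebra. By dominated convergence, if $f$ is bounded and continuous with a limit $f(\infty)$ at infinity, then
\begin{equation}\label{dct}
\lim_{t\to0}\int f(\lambda/t)\,d\mu(\lambda)=f(\infty).
\end{equation}

Third, let $V$ and $W$ be selfadjoint tuples with $W\subset W^*(V)$, and fix any cutoff for $V$. Then good microstates of $V$ extend to microstates of $(V,W)$ of any prescribed accuracy, with the matrix for $W_j$ of norm at most $\|W_j\|$. Indeed, a sequence of counterexamples would embed $W^*(V)$ into a matrix ultraproduct, and lifting the image of $W$ would give a contradiction.

We begin the upper bound by absorbing the part of $S$ that is tangent to the orbit of $X$.

\begin{lemma}\label{normal}
Let $0<\eta\le1/2$. There are a selfadjoint $H\in M$ and a selfadjoint $p$-tuple $T$ in $M$ with
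\[
\|T\|_2^2\le p-1+\eta^2,\qquad\|\partial_X^*T\|_2\le2\sqrt p\,R\,\eta,
\]
such that $X^\epsilon=e^{i\epsilon H}Xe^{-i\epsilon H}$ satisfies $X+\epsilon S=X^\epsilon+\epsilon T+O(\epsilon^2)$ in operator norm.
\end{lemma}

\begin{proof}
Since $\mu(\{0\})=0$, there is a real polynomial $f$ with $\int(1-\lambda f(\lambda))^2d\mu\le\eta^2$. Put $H=f(\Delta_X)\partial_X^*S$ and $T=S-\partial_XH$. The last assertion is then Taylor's formula.

By freeness, the $S_j$ generate $p$ orthogonal copies of the bimodule $L^2(N)\otimes L^2(N)$. Because $\tau\otimes\tau$ is a trace, it follows that
\[
\langle g(\Delta_X)\partial_X^*S,\partial_X^*S\rangle=\int\lambda g(\lambda)\,d\mu(\lambda)
\]
for every polynomial $g$. Consequently
\[
\|T\|_2^2=p-1+\int(1-\lambda f)^2d\mu,\qquad\|\partial_X^*T\|_2^2=\int\lambda(1-\lambda f)^2d\mu .
\]
Both bounds follow, as $\mu$ is supported in $[0,4pR^2]$.
\end{proof}

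\begin{lemma}\label{tube}
Let $0<\eta\le1/2$ and $\rho,C>0$. Let $\Omega_\epsilon(m,k,\gamma)$ be the set of selfadjoint matrix tuples $A+\epsilon T+E$ with
\[
A\in\Gamma_R(X;m,k,\gamma),\quad\|T_j\|\le\rho,\quad\|T\|_2^2\le p-1+\eta,\quad\|E\|_2\le C\eta\epsilon .
\]
There is a constant $C'$, depending only on $C$ and $p$, such that for all small $\epsilon$,
\[
\inf_{m,\gamma}\limsup_{k\to\infty}k^{-2}\log\vol\Omega_\epsilon(m,k,\gamma)\le h(N)+\Phi_X(\epsilon)+C'\eta .
\]
\end{lemma}

\begin{proof}
Choose a maximal family in $\Gamma_R(X;m,k,\gamma)$ whose orbits are more than $\eta\epsilon$ apart. Every point of $\Omega_\epsilon(m,k,\gamma)$ is unitarily conjugate to a tuple $A+\epsilon T+E$ with $A$ in this family, $T$ as in the statement, and $\|E\|_2\le(C+1)\eta\epsilon$. Let $\Omega(A)$ be the set of all conjugates of such tuples for one fixed $A$.

The function
\[
F(Y)=\int\exp\Big(-\frac{k^2\|Y-UAU^*\|_2^2}{2(1+\eta)\epsilon^2}\Big)dU
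\]
is invariant under conjugation, and its Lebesgue integral is $(2\pi(1+\eta)\epsilon^2)^{pk^2/2}$. We have $\|V+E\|_2^2/(1+\eta)\le\|V\|_2^2+\|E\|_2^2/\eta$ for any tuple $V$, so Lemma \ref{cayley} bounds $F$ from below on $\Omega(A)$. Markov's inequality then gives
\begin{multline*}
k^{-2}\log\vol\Omega(A)\le\frac p2\log\big(2\pi(1+\eta)\epsilon^2\big)+\frac{(C+1)^2\eta}2+\frac{p-1+\eta}2\\
+k^{-2}\log\omega_k+\frac12\int\log\big((1+\eta)\epsilon^{-2}\lambda+c\big)\,d\mu_A ,
\end{multline*}
where $c$ does not depend on $\epsilon$.

Let $k\to\infty$ and then improve $m,\gamma$. The number of sets $\Omega(A)$ contributes $h_{\eta\epsilon}\le h(N)$, the term $k^{-2}\log\omega_k$ tends to $3/4$ by \eqref{omega}, and $\mu_A$ is replaced by $\mu$. By \eqref{dct}, for small $\epsilon$ the last integral is then at most $\int\log(1+\lambda/\epsilon^2)\,d\mu+2\eta$. The result follows, since
\begin{equation}\label{phi}
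\Phi_X(\epsilon)=\frac p2\log(2\pi e\epsilon^2)+\frac14+J(\epsilon^2),\qquad J(t):=\frac12\int\log\Big(1+\frac\lambda t\Big)d\mu .\qedhere
\end{equation}
\end{proof}

For the lower bound we estimate how much a noisy point of an orbit reveals about the conjugating unitary. Let $U$ be a Haar unitary and let $G$ be a $p$-tuple of GUE matrices, all independent. Write $I_A(t)$ for $k^{-2}$ times the mutual information of $U$ and $UAU^*+\sqrt t\,G$.

\begin{lemma}\label{info}
Let $0<\eta\le1/2$. For every sufficiently small $\epsilon$, good microstates $A$ of $X$ satisfy
\[
I_A(\epsilon^2)\geq J(\epsilon^2)+\tfrac14-9\eta .
\]
\end{lemma}

\begin{proof}
Take $\varphi$ from Lemma \ref{rate}. By \eqref{dct} there is $t_0$ with $\int\varphi(\lambda/t)\,d\mu\geq-\eta$ for all $t\le t_0$. Fix $\epsilon^2<t_0$ and put $a=1+4\eta$.

Let $Y=UAU^*+\sqrt t\,G$, let $\nu_Y$ be the conditional law of $U$ given $Y$, and put
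\[
B_Y=\mathbb E(UAU^*\mid Y),\qquad \sigma(t)=\mathbb E\|UAU^*-B_Y\|_2^2 .
\]
Then $I_A(t)=k^{-2}\,\mathbb E D(\nu_Y)$. Apply Lemma \ref{rate} to $\nu_Y$ and $B_Y$, and take expectations. For good microstates $A$, and simultaneously for all $t\in[\epsilon^2,t_0]$, this gives
\begin{equation}\label{ode}
I_A(t)\geq J(t)+\frac34-6\eta-a\,\frac{\sigma(t)}{2t}.
\end{equation}

The identity of \cite{GSV} states that, for a square integrable random vector $V$ and an independent standard Gaussian vector $G$, the derivative in $s$ of the mutual information of $V$ and $\sqrt s\,V+G$ is half the mean square error of the conditional expectation of $V$. In the variable $u=\log(1/t)$ it reads $dI_A/du=\sigma(t)/2t$. Also $dJ/du\le1/2$. So \eqref{ode} shows that $g=I_A-J$ satisfies
\[
a\,\frac{dg}{du}+g\geq\frac34-6\eta-\frac a2=\frac14-8\eta .
\]
At $t=t_0$ we have $g\geq-J(t_0)$. Integrating from $t_0$ to $\epsilon^2$ yields
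\[
I_A(\epsilon^2)-J(\epsilon^2)\geq\frac14-8\eta-\Big(\frac14+J(t_0)\Big)\Big(\frac{\epsilon^2}{t_0}\Big)^{1/a}.
\]
The last term is at most $\eta$ once $\epsilon$ is small, independently of $A$ and $k$.
\end{proof}

We now have both halves of Theorem A.

\begin{theorem}\label{main}
$\lim_{\epsilon\to0}[\chi(X+\epsilon S:S)-\Phi_X(\epsilon)]=h(N)$.
\end{theorem}

\begin{proof}
Fix $0<\eta\le1/2$. Take $T$ and $X^\epsilon$ from Lemma \ref{normal}, and let $\rho\geq\max_j\|T_j\|$. Both tuples lie in $W^*(X+\epsilon S,S)$, and $X^\epsilon$ has the law of $X$. For small $\epsilon$ we have $\|X+\epsilon S-X^\epsilon-\epsilon T\|_2<\eta\epsilon$. So for any $m,\gamma$ and any cutoff $R'$, the good microstates of $X+\epsilon S$ in the presence of $S$ lie in $\Omega_\epsilon(m,k,\gamma)$, with $C=1$. Lemma \ref{tube} gives
\[
\chi(X+\epsilon S:S)\le h(N)+\Phi_X(\epsilon)+C'\eta .
\]
As $\eta$ is arbitrary, the upper limit in the theorem is at most $h(N)$.

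For the lower limit, fix $\eta$ and $\delta>0$. Let $\epsilon<\min(1,\delta/(6\sqrt p))$ be small enough for Lemma \ref{info}. Given $m$ and $\gamma$, put $\Gamma=\Gamma_{R+3}(X+\epsilon S:S;m,k,\gamma)$. For a microstate $A$ of $X$, let $\Theta(A)$ be the set of points of $\Gamma$ at distance less than $\delta/2$ from the orbit of $A$, and put $Y=UAU^*+\epsilon G$.

GUE matrices are asymptotically free from deterministic matrices, uniformly over bounded tuples \cite{V4}, and $\max_j\|G_j\|\le3$ with probability tending to $1$. We can therefore choose $m',\gamma'$ so that
\[
\theta:=\mathbb P\big(Y\in\Theta(A)\big)\to1\qquad(k\to\infty)
\]
uniformly for $A\in\Gamma_R(X;m',k,\gamma')$. We may assume that Lemma \ref{info} applies to these $A$.

Let $q$ be the density of $Y$. It is a mixture of Gaussian densities with bounded centers, so $|\log q(y)|\le C_\epsilon k^2(1+\|y\|_2^2)$. By Cauchy--Schwarz, the complement of $\Theta(A)$ contributes $o(k^2)$ to the differential entropy $-\int q\log q$. By Jensen's inequality, $\Theta(A)$ contributes at most $\theta\log(\vol\Theta(A)/\theta)$. On the other hand, the differential entropy equals
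\[
k^2\Big(\frac p2\log(2\pi e\epsilon^2)+I_A(\epsilon^2)\Big).
\]
Lemma \ref{info} and \eqref{phi} now give, uniformly in $A$,
\[
k^{-2}\log\vol\Theta(A)\geq\Phi_X(\epsilon)-9\eta-o(1).
\]

Orbits more than $\delta$ apart give disjoint sets $\Theta(A)$. Hence
\[
\limsup_{k\to\infty}k^{-2}\log\vol\Gamma\geq h_\delta+\Phi_X(\epsilon)-9\eta .
\]
Take the infimum over $m$ and $\gamma$, let $\epsilon\to0$, and finally let $\eta,\delta\to0$.
\end{proof}

\section{Property T and the Free Entropy of $X+\epsilon S$}

In this section $N$ is a $\mathrm{II}_1$ factor and $X$ satisfies \eqref{kazhdan}. Put $Y=X+\epsilon S$ and $Q=W^*(Y)$. A microstate of $Y$ is no longer assumed to come with a microstate of $S$, so we must recover a microstate of $X$ from $Y$ alone. Since we want the constant term, the error in this recovery has to be much smaller than $\epsilon$.

Fix $0<\eta\le1/2$, take $T$ and $X^\epsilon$ from Lemma \ref{normal}, and let $\rho\geq\max_j\|T_j\|$. The letter $C$ denotes constants that depend only on $p$, $R$ and $\kappa$. Terms written $O(\cdot)$ may also depend on $\eta$.

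\begin{lemma}\label{recover}
For all small $\epsilon$ there is $s\in[1,1+C\eta^2\epsilon^2]$ with the following property. Put $k'=k+\lfloor(s-1)k\rfloor$. For any $m,\gamma$ and any cutoff, every good $k\times k$ microstate $B$ of $Y$ satisfies
\[
B\oplus0\in\Omega_\epsilon(m,k',\gamma),
\]
where $\Omega_\epsilon$ is the set of Lemma \ref{tube} with a constant $C$ as above.
\end{lemma}

\begin{proof}
The bimodule $L^2(M)\ominus L^2(N)$ is a multiple of $L^2(N)\otimes L^2(N)$, so the $N$-central vectors of $L^2(M)$ are scalars. If $\xi\in Q'\cap M$ has trace zero, then \eqref{kazhdan} gives
\[
\kappa\|\xi\|_2^2\le\epsilon^2\sum_j\|[S_j,\xi]\|_2^2\le16p\epsilon^2\|\xi\|_2^2 .
\]
Thus $Q$ is a factor for small $\epsilon$. It is of type $\mathrm{II}_1$, because the law of $Y_1$ has no atoms \cite{Bi}.

Let $\mathcal N=\langle M,e\rangle$ be the basic construction for $Q\subset M$. It is a semifinite factor with $e\mathcal Ne=Qe$, and we normalize its trace by $\Tr(e)=1$. Norms $\|\cdot\|_2$ in $\mathcal N$ refer to $\Tr$. For $x\in M$ we have $\|[x,e]\|_2\le2\|x\|_2$.

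Since $e$ commutes with $Y$, Lemma \ref{normal} gives $[X^\epsilon_j,e]=-\epsilon[T_j,e]+O(\epsilon^2)$ in $L^2(\mathcal N)$. By the Jacobi identity,
\[
\sum_j\big[X_j^\epsilon,[X_j^\epsilon,e]\big]=-\epsilon\Big[\sum_j[X_j^\epsilon,T_j],e\Big]-\epsilon\sum_j\big[T_j,[X_j^\epsilon,e]\big]+O(\epsilon^2).
\]
The second term on the right is $O(\epsilon^2)$. The first has norm at most $2\epsilon\|\partial_X^*T\|_2+O(\epsilon^2)$. So $\|\Delta_{X^\epsilon}e\|_2\le C\eta\epsilon$ for small $\epsilon$.

Regard $L^2(\mathcal N)$ as a bimodule over $N^\epsilon=W^*(X^\epsilon)\cong N$, and let $a$ be the projection of $e$ onto the central vectors. By \eqref{kazhdan},
\[
\|e-a\|_2\le\kappa^{-1}\|\Delta_{X^\epsilon}e\|_2 .
\]
The vector $a$ lies in the closed convex hull of the conjugates of $e$ by unitaries of $N^\epsilon$, so it is a positive contraction in $\mathcal N$. Its spectral projection $f=1_{(1/2,1]}(a)$ commutes with $N^\epsilon$, and it is a closest projection to $a$ in $\|\cdot\|_2$. Therefore
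\[
\|e-f\|_2\le2\|e-a\|_2\le C\eta\epsilon .
\]

Write $ef=v|ef|$ for the polar decomposition, and put $e_0=vv^*\le e$ and $f_0=v^*v\le f$. We have $\Tr(e_0)=\Tr(f_0)\geq\Tr(v^*f)=\Tr|ef|\geq\Tr(ef)$. It follows that
\[
\|v-f\|_2\le\|e-f\|_2,\qquad\Tr(e-e_0)+\Tr(f-f_0)\le\|e-f\|_2^2 .
\]
Passing to $M_2(\mathcal N)$ if necessary, extend $v$ to a partial isometry $w$ with $w^*w=f$ which carries $f-f_0$ onto a projection $e'$ orthogonal to $e$. Then $\|w-e\|_2\le3\|e-f\|_2$. Set $g=e+e'$ and $s=\Tr(g)$, so that $1\le s\le1+C\eta^2\epsilon^2$. The algebra compressed by $g$ is a corner of $M_2(Q)$ in which $e$ is the matrix unit $e_{11}$.

Since $N$ is a factor, $X'=wX^\epsilon w^*$ has the law of $X$ for the normalized trace of the corner determined by $ww^*$. The tuple $T'=eTe$ satisfies $\|T'_j\|\le\rho$ and $\|T'\|_2\le\|T\|_2$. Moreover,
\begin{equation}\label{decomp}
\|Ye-X'-\epsilon T'\|_2\le C\eta\epsilon,\qquad\Tr(g-ww^*)\le C\eta^2\epsilon^2 .
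\end{equation}

Now consider any bounded sequence of microstates $B_n$ of $Y$, with dimensions $k_n\to\infty$ and moments converging to those of $Y$. It embeds $Q$ into $\prod_\omega M_{k_n}(\mathbb C)$. Hence it embeds $gM_2(Q)g$ into $\prod_\omega M_{k_n'}(\mathbb C)$, sending $Ye$ to $(B_n\oplus0)_n$.

The presence of $X'$ shows that $N$ embeds into a matrix ultraproduct. Taking direct sums and padding, we see that $X$ has microstates of any given accuracy in all large dimensions. So if $g\neq ww^*$, the corner of the ultraproduct determined by $g-ww^*$ contains a unital copy of $X$. Add this copy to $X'$. The resulting tuple has the law of $X$, and by \eqref{decomp} it is within $C\eta\epsilon$ of $X'$.

Lift this tuple and $T'$ to matrices with the same norm bounds. Normalizing the trace only decreases the norms $\|\cdot\|_2$, since $s\geq1$. Thus $B_n\oplus0\in\Omega_\epsilon(m,k_n',\gamma)$ for $\omega$-almost all $n$, after enlarging $C$. So there is no sequence of counterexamples to the lemma.
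\end{proof}

\begin{theorem}\label{T}
If $X$ is a Kazhdan tuple generating a $\mathrm{II}_1$ factor $N$, then
\[
\lim_{\epsilon\to0}\big[\chi(X+\epsilon S)-\Phi_X(\epsilon)\big]=h(N).
\]
\end{theorem}

\begin{proof}
Since $\chi(Y)\geq\chi(Y:S)$, Theorem \ref{main} gives the lower bound. For the upper bound we may assume $h(N)<\infty$.

Let $\Gamma$ be a space of $k\times k$ microstates of $Y$ to which Lemma \ref{recover} applies. In $(M_{k'}^{sa}(\mathbb C))^p$, the orthogonal complement of the $k\times k$ corner has dimension $n=p(k'^2-k^2)$. Let $\mathcal B$ be the Euclidean ball of radius $\sqrt n$ in this complement. It contains a unit cube, so its volume is at least $1$. Its elements satisfy
\[
\|Z\|_2^2\le n/k'^2\le2p(s-1)\le C\eta^2\epsilon^2 .
\]
Hence $(\Gamma\oplus0)+\mathcal B\subset\Omega_\epsilon(m,k',\gamma)$, after enlarging $C$ once more.

The map $B\mapsto B\oplus0$ expands Euclidean lengths by $\sqrt{k'/k}\geq1$. It follows that $\vol\Gamma\le\vol\Omega_\epsilon(m,k',\gamma)$. As $k'/k\to s$, Lemma \ref{tube} gives
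\[
\chi(Y)\le s^2\big(h(N)+\Phi_X(\epsilon)+C'\eta\big).
\]
Here $s^2-1=O(\epsilon^2)$ and $\Phi_X(\epsilon)=O(|\log\epsilon|)$. Let $\epsilon\to0$, and then $\eta\to0$.
\end{proof}

Theorem B follows. Indeed, \eqref{kazhdan} applied to $L^2(N)\otimes L^2(N)$ shows that $\mu$ is supported in $[\kappa,\infty)$, so $\int\log(\lambda+\epsilon^2)\,d\mu$ converges to the finite number $\int\log\lambda\,d\mu$. Finally, $h(N)<\infty$ by \cite{HJK}.

\begin{remark}\label{groups}
Let $\Lambda$ be an infinite group generated by $g_1,\dots,g_n$, and let $X$ consist of the real and imaginary parts of the $g_i$ in $L(\Lambda)$. On any bimodule, $\Delta_X\xi=\sum_i(2\xi-g_i\xi g_i^{-1}-g_i^{-1}\xi g_i)$. So $\mu$ is the spectral measure of the Laplacian of the Cayley graph, and $\mathbf t=\int\log\lambda\,d\mu$ is Lyons' tree entropy \cite{L}, which is finite. Theorem A becomes
\[
\chi(X+\epsilon S:S)=(2n-1)\log\epsilon+\tfrac12\mathbf t+n\log(2\pi e)+\tfrac14+h(L(\Lambda))+o(1)
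\]
whenever $h(L(\Lambda))$ is finite. For the standard generators of $\mathbb Z^2$, one has $h=0$ and $\mathbf t=4\mathsf C/\pi$, where $\mathsf C$ is Catalan's constant.

If $\Lambda$ is ICC and has property T, then $X$ is a Kazhdan tuple, and the same formula holds for $\chi(X+\epsilon S)$. For $SL_3(\mathbb Z)$ the term $h$ vanishes by \cite{H}, because this group is residually finite and is generated by a chain of elementary matrices in which consecutive terms commute.
\end{remark}

\begin{remark}
Theorem A gives the universal lower bound $\chi(X+\epsilon S:S)\geq\Phi_X(\epsilon)-o(1)$ for generators of any diffuse algebra that embeds into $R^\omega$. This bound is attained exactly when $h(N)=0$. Combined with the inequality $\chi\le\chi^*$ of \cite{BCG}, Theorem A also gives a bound that does not mention microstates:
\[
h(N)\le\liminf_{\epsilon\to0}\big[\chi^*(X+\epsilon S)-\Phi_X(\epsilon)\big].
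\]
\end{remark}

\begin{remark}
We do not know whether a property T factor can have $h(N)>0$. By \cite{HJK}, this is equivalent to the existence of a property T algebra, necessarily with infinite dimensional center, that is not strongly $1$-bounded. By Theorem \ref{T}, it is also equivalent to the existence of a Kazhdan tuple for which $\chi(X+\epsilon S)-\Phi_X(\epsilon)$ has a positive limit.
\end{remark}

\end{document}
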